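\documentclass[10pt,a4paper,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm,enumerate}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\T}{\mathbb{T}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\eps}{\varepsilon}

\title[Minimal Kolmogorov diffeomorphisms]{Construction of smooth minimal
diffeomorphisms of the three-torus with the Kolmogorov property}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
By a theorem of Katok, a smooth minimal surface diffeomorphism has zero entropy.
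Herman showed that this fails in dimension four. His example preserves a volume
of positive entropy, but it is an extension of an irrational rotation and hence
not mixing.

We construct a volume-preserving $C^\infty$-diffeomorphism of the three-torus
which is minimal and has the Kolmogorov property. So minimality is compatible
with completely positive entropy of the volume, already in the lowest dimension
that Katok's theorem allows. The same holds on all tori of higher dimension, and
for flows from dimension four on. The proof uses a version of the Anosov--Katok
method that produces positive Lyapunov exponents and controls the lifts to all
finite covers of the fibre.\medskip

\noindent{\em 2020 Mathematics Subject Classification.} 37C40 (primary),
37A35, 37B05, 37D25 (secondary).
\end{abstract}

\maketitle

\section{Introduction}

In smooth dynamics, positive entropy usually comes with many closed invariant
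sets. For $C^{1+\alpha}$-diffeomorphisms of surfaces this is a theorem: Katok
proved that positive entropy forces hyperbolic periodic orbits \cite{Katok1980}.
The same is true for smooth flows without fixed points on three-manifolds
\cite{LianYoung}. Both smoothness and low dimension are needed here. Rees found a
minimal homeomorphism of the two-torus with positive entropy \cite{Rees}, and
B\'eguin, Crovisier and Le Roux made such examples uniquely ergodic \cite{BCL}.
Herman constructed a minimal real-analytic diffeomorphism of positive entropy on
a closed four-manifold \cite{Herman}.

Herman's example leaves two questions. The first concerns dimension three, which
lies between his result and Katok's. Lin and Tian recently realised prescribed
entropy functions on isolated minimal Cantor sets of diffeomorphisms in every
dimension $d\geq3$ \cite{LinTian}, but these diffeomorphisms are not minimal
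themselves. The second question is how random the volume can be. Herman's map is
a skew product over an irrational rotation, so that it has a non-trivial factor
of zero entropy. On the other hand, the familiar smooth systems which are both
minimal and mixing, such as horocycle flows or Fayad's reparametrised linear flows
\cite{Fayad}, have zero entropy. To our knowledge, the literature contains neither a
smooth minimal diffeomorphism of positive entropy in dimension three, nor a smooth
minimal diffeomorphism with the Kolmogorov property for a volume in any dimension.
We provide both at once.

\begin{thm}\label{t.diffeo}
For every $d\geq 3$ there is a $C^\infty$-diffeomorphism $f$ of $\T^d$ such that
\begin{enumerate}[(a)]
\item $f$ preserves Lebesgue measure;
\item $f$ is minimal;
\item $f$ has the Kolmogorov property with respect to Lebesgue measure. In
particular, $f$ has positive metric entropy and is mixing of all orders.
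\end{enumerate}
\end{thm}

\begin{thm}\label{t.flow}
For every $d\geq4$ there is a $C^\infty$-flow on $\T^d$ which preserves Lebesgue
measure, is minimal and has the Kolmogorov property.
\end{thm}

By the results quoted above, neither bound on $d$ can be lowered. We do not prove
that the examples are Bernoulli. Nor do we obtain unique ergodicity, and the
results of Sun on skew products with hyperbolic fibres \cite{Sun} indicate that
this would require a different type of construction.

Both theorems are derived from the existence of a suitable skew product. Its
properties are defined in Section~\ref{s.skew}.

\begin{thm}\label{t.skew}
There is a $C^\infty$-skew product $F$ of $\T^1\times\T^2$ over an irrational
rotation, with area-preserving fibre maps and isotopic to the identity, such that
\begin{enumerate}[(a)]
\item $F$ is minimal;
\item the fibre Lyapunov exponent $\lambda(F)$ of Lebesgue measure is positive;
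\item for every $k\in\N$, the fibre square of the lift of $F$ to
$\T^1\times\R^2/k\Z^2$ is ergodic.
\end{enumerate}
\end{thm}

We obtain $F$ as a limit of periodic maps, following Anosov and Katok
\cite{AnosovKatok,FathiHerman,FayadKatok}. Each approximant stretches the fibres
during the first half of its period and undoes this during the second half. A tiny
perturbation at the two turning points destroys the cancellation, and this gives
stretching on a longer time scale. Delicate cancellations of this kind also occur
in the work of Wang and You on smooth linear cocycles \cite{WangYou}, and periodic
approximation was used by Avila to produce positive exponents for limit-periodic
operators \cite{Avila}. Our perturbations are random shears, as in
\cite{Pierrehumbert}, and the use of small noise to prevent cancellation of
derivatives is familiar from \cite{BXY}.

The rotation factor of $F$ is then removed by delaying each orbit according to its
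winding in the fibre. Orbit-dependent delays are a classical source of the
Kolmogorov property \cite{OrnsteinSmorodinsky,KatokK}. What we need to know about
the winding is expressed by (c). The technique of controlling the lifts to all
finite covers during an Anosov--Katok construction appears in the work of Haupt and
J\"ager \cite{HauptJaeger}, where it serves to exclude eigenvalues. Here it serves
to exclude factors of zero entropy.\medskip

\noindent{\em Structure of the article:}\ Section~\ref{s.prelim} collects the
required facts from ergodic theory and Pesin theory, together with two lemmas on
random shears. In Section~\ref{s.criterion}, we show how a skew product as in
Theorem~\ref{t.skew} gives rise to minimal Kolmogorov systems. The skew product is
constructed in Section~\ref{s.construction}. Its lifts are treated in
Section~\ref{s.lifts}, where the proofs of all three theorems are completed.

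\section{Preliminaries}\label{s.prelim}

\subsection{Topological and measure-preserving dynamics}

We write $\T^d=\R^d/\Z^d$ and refer to \cite{Walters} for background. A
homeomorphism or flow on a compact metric space is {\em minimal} if all its orbits
are dense. An automorphism of a standard probability space has a largest factor of
zero entropy, the {\em Pinsker factor}. The corresponding $\sigma$-algebra is
invariant under all commuting automorphisms. The automorphism has the {\em
Kolmogorov property} if its Pinsker factor is trivial, and a flow has this property
if its time-one map has it.

\subsection{Pesin theory}

Part (a) of the following statement is a consequence of
\cite[Theorem B]{LedrappierYoung}. The other parts are the stable manifold and
absolute continuity theorems of Pesin, see \cite{Pesin} and
\cite[Chapters 7 and 8]{BarreiraPesin}.

\begin{thm}\label{t.pesin}
Let $f$ be a $C^\infty$-diffeomorphism of a closed manifold which preserves a
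smooth volume. Suppose that almost every point has exactly one positive and one
negative Lyapunov exponent, counted with multiplicity.
\begin{enumerate}[(a)]
\item If $\pi$ is the Pinsker factor map, there is a Borel set $\Omega$ of full
volume such that $\pi(x)=\pi(x')$ whenever $x,x'\in\Omega$ lie on a common stable
or on a common unstable manifold.
\item A set of full volume has full length in $W^u_{\rm loc}(x)$ for almost every
$x$.
\item There is a compact set $\Lambda$ of positive volume on which the curves
$W^s_{\rm loc}(x)$ and $W^u_{\rm loc}(x)$ have uniform size and bounded $C^2$-norm,
and depend continuously on $x$ in the $C^1$-topology.
\item The holonomy along the curves $W^s_{\rm loc}(x)$, $x\in\Lambda$, between two
small transverse hypersurfaces is absolutely continuous. Its Jacobian has a
positive lower bound which depends only on $\Lambda$, on a lower bound for the
angles and on an upper bound for the $C^2$-norms of the hypersurfaces.
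\end{enumerate}
\end{thm}

\subsection{Skew products and their lifts}\label{s.skew}

Let $\cG$ be the group of $C^\infty$-diffeomorphisms $g$ of $\R^2$ which commute
with integer translations and satisfy $\det Dg=1$. It acts on each of the tori
$\R^2/k\Z^2$. Let
\[
\cL(g)\ =\ \int_{\T^2}\log\|Dg(y)\|\,dy .
\]
Then $\cL(g)=\cL(g^{-1})\geq0$ and $\cL(gg')\leq\cL(g)+\cL(g')$.

A family $G:\T^\nu\to\cG$ is called smooth if $(s,y)\mapsto G(s)y$ is $C^\infty$.
Together with $\beta\in\T^\nu$, it defines
\[
\hat F:\T^\nu\times\R^2\to\T^\nu\times\R^2,\qquad (s,y)\mapsto(s+\beta,G(s)y).
\]
The induced map $F$ of $\T^\nu\times\T^2$ is what we call a {\em skew product}. We
say it is {\em isotopic to the identity} if $\hat F$ is joined to the identity by a
smooth path of diffeomorphisms which commute with the translations by $\Z^2$. Put
$G^m(s)=G(s+(m-1)\beta)\cdots G(s)$. The {\em fibre Lyapunov exponent} is
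\[
\lambda(F)\ =\ \lim_{m\to\infty}\frac1m\int\cL(G^m(s))\,ds .
\]
The {\em fibre square of the $k$-th lift} is the map
\[
F^{[k]}(s,y,y')\ =\ (s+\beta,G(s)y,G(s)y')
\qquad\text{on }\ \T^\nu\times(\R^2/k\Z^2)^2 .
\]
Ergodicity of these maps always refers to normalised Lebesgue measure.

For smooth $B,B':\T^1\to\cG$ and $r\geq 1$, let $\|B\|_r$ be $2$ plus the supremum
of all partial derivatives of order at most $r$, in $(s,y)$, of $B(s)y-y$ and
$B(s)^{-1}y-y$. Let $d_r(B,B')$ be the $C^r$-norm of $B(s)y-B'(s)y$. Products and
inverses of families are taken pointwise. The chain rule and the mean value theorem
give the following bounds, in which $c$ depends only on $r$. First,
\begin{equation}\label{e.product}
\|B_1\cdots B_m\|_r\ \leq\ \big(\|B_1\|_r\cdots\|B_m\|_r\big)^{c}
\qquad\text{for all }m .
\end{equation}
Secondly, if $K$ bounds the $\|\cdot\|_{r+1}$-norms of all four families, then
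\begin{equation}\label{e.difference}
d_r(B_1B_2,B_1'B_2')\ \leq\ K^c\big(d_r(B_1,B_1')+d_r(B_2,B_2')\big).
\end{equation}
Thirdly, if $\psi_i(s)=s+\xi_i(s)$ and $K=2+\max_i\|\xi_i\|_{C^r}$, then
\begin{equation}\label{e.reparam}
\|B\circ\psi_1\|_r\leq(K\|B\|_r)^c,\qquad
d_r(B\circ\psi_1,B\circ\psi_2)\leq(K\|B\|_{r+1})^c\|\xi_1-\xi_2\|_{C^r}.
\end{equation}
These bounds are local in $s$. In particular, the last one only involves $B$ on the
segments between $\psi_1(s)$ and $\psi_2(s)$.

\subsection{Random shears}

For $a\in\R^3$, let $P_a(u)=a_0+a_1\cos2\pi u+a_2\sin2\pi u$. For
$\omega=(a,b)\in\R^3\times\R^3$, define $S_\omega\in\cG$ as the composition
\[
(y_1,y_2)\ \mapsto\ (y_1+P_a(y_2),y_2)=:(y_1',y_2)\ \mapsto\ (y_1',y_2+P_b(y_1')).
\]
By a {\em random parameter} we mean a pair $\omega=(a,b)$ in which $a$ and $b$ are
independent and uniformly distributed in the unit ball of $\R^3$. Small random
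shears prevent cancellation of derivatives, at a cost that is only logarithmic in
their size.

\begin{lem}\label{l.growth}
There is a constant $c_0$ with the following property. Let $0<\delta\leq1/100$ and
$g_0,\ldots,g_N\in\cG$, and let $\omega_1,\ldots,\omega_N$ be independent random
parameters. Then
\[
\Xi\ =\ N+\sum_{l=0}^N\cL(g_l)-
\cL\big(g_NS_{\delta\omega_N}g_{N-1}\cdots g_1S_{\delta\omega_1}g_0\big)
\]
satisfies $\Xi\geq0$ and $\E\,\Xi\leq c_0N\log(1/\delta)$.
\end{lem}

\begin{proof}
Since $\cL(S_{\delta\omega})\leq1$, subadditivity gives $\Xi\geq0$. For the other
bound, we first show that for all $g\in\cG$, $y\in\R^2$ and unit vectors $v$
\begin{equation}\label{e.onestep}
\E\log\|D(gS_{\delta\omega})(y)v\|\ \geq\
\E\log\|Dg(S_{\delta\omega}y)\|-c\log(1/\delta),
\end{equation}
with an absolute constant $c$.

Write $a$ in an orthonormal basis whose last vector is
$(0,-\sin2\pi y_2,\cos2\pi y_2)$. The first two coordinates determine $P_a(y_2)$,
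and hence $y_1'=y_1+\delta P_a(y_2)$. Given these two coordinates, $P_a'(y_2)$ is
uniformly distributed in an interval $[-2\pi w,2\pi w]$, where $0<w\leq1$ and
$\E\log(1/w)$ is a finite absolute constant. Treat $b$ in the same way at the point
$y_1'$, with $w'$ in place of $w$. Given the four coordinates, the point
$S_{\delta\omega}y$ is fixed, and
\[
DS_{\delta\omega}(y)=\begin{pmatrix}1&0\\ \xi'&1\end{pmatrix}
\begin{pmatrix}1&\xi\\0&1\end{pmatrix},
\]
where $\xi$ and $\xi'$ are independent and uniform on centred intervals of radii
$2\pi\delta w$ and $2\pi\delta w'$. At the point $S_{\delta\omega}y$, choose a unit
vector $\eta$ with $\|Dg\,z\|\geq\|Dg\|\,|\langle\eta,z\rangle|$ for all $z$. We have
\[
\langle\eta,DS_{\delta\omega}(y)v\rangle=(\eta_1v_1+\eta_2v_2)+\xi\,\eta_1v_2
+\xi'\eta_2v_1+\xi\xi'\eta_2v_2 .
\]
As $\sum_{i,j}(\eta_iv_j)^2=1$, one of the four coefficients has modulus at least
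$1/4$. Now, if $\xi$ is uniform on $[-\rho,\rho]$ with $\rho\leq1$, then
\[
\E\log|A+B\xi|\ \geq\ \log\max\{|A|,|B|\}+\log\rho-2 .
\]
Indeed, the left side is always at least $\log(|B|\rho)-1$, and it is at least
$\log(|A|/2)$ if $|B|\rho\leq|A|/2$. Applying this to $\xi'$ and then to $\xi$ gives
\eqref{e.onestep}.

Finally, let $y$ be uniformly distributed in $\T^2$ and let $v(y)$ be a measurable
choice of a most expanded unit vector of $Dg_0(y)$. The logarithmic growth of $v(y)$
under the whole composition is the sum of its growth under $g_0$ and under the maps
$g_lS_{\delta\omega_l}$. The point and the direction which enter the $l$-th of these
maps are independent of $\omega_l$. Moreover, for any values of the parameters, the
point which enters $g_l$ is uniformly distributed. By \eqref{e.onestep}, the
expected growth is therefore at least $\sum_l\cL(g_l)-cN\log(1/\delta)$.
\end{proof}

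Large random shears spread out pairs of points on every finite cover.

\begin{lem}\label{l.pairs}
Fix $k\in\N$. For a random parameter $\omega$, let $p_M(y,y')$ be the total variation
distance between the law of $(S_{M\omega}y,S_{M\omega}y')$ in $(\R^2/k\Z^2)^2$ and
the uniform law. Then $\iint p_M(y,y')\,dy\,dy'\to0$ as $M\to\infty$.
\end{lem}

\begin{proof}
Let $\kappa_M(u,u')$ be the total variation distance between the law of
$M(P_a(u),P_a(u'))$ in $(\R/k\Z)^2$ and the uniform law. If $u-u'\notin\Z$, the
linear map $a\mapsto(P_a(u),P_a(u'))$ is onto, so that its value has a density. The
periodisations of the dilates of an integrable density converge in $L^1$ to a
constant. (For continuous densities of compact support they are Riemann sums, and
the general case follows by approximation.) Hence $\kappa_M\to0$ almost everywhere.
The first shear acts on the first coordinates and the second one, independently, on
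the second coordinates. This gives
$p_M(y,y')\leq\kappa_M(y_2,y_2')+\iint\kappa_M$, and dominated convergence applies.
\end{proof}

\section{A criterion for the Kolmogorov property}\label{s.criterion}

\begin{prop}\label{p.criterion}
Let $F$ be a skew product on $\T^\nu\times\T^2$ which is isotopic to the identity.
Suppose that $F$ is minimal, that $\lambda(F)>0$ and that $F^{[k]}$ is ergodic for
all $k\in\N$. Then there are a $C^\infty$-diffeomorphism of $\T^{\nu+2}$ and a
$C^\infty$-flow on $\T^{\nu+3}$ which preserve Lebesgue measure, are minimal and
have the Kolmogorov property.
\end{prop}

We treat both cases together. For the diffeomorphism, let $\K=\Z$ and
$\alpha(y)=y_1$. For the flow, let $\K=\R$ and $\alpha(y)=y_1+\sqrt2\,y_2$. In both
cases $\Delta=\alpha(\Z^2)$ is a countable dense subgroup of $\K$ which contains
$\Z$. Fix a smooth path from the identity to $\hat F$, and an integer $\ell$ which
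exceeds by at least one the displacement of $\alpha(y)$ under all maps of this path.
On $X=\T^\nu\times\R^2\times\K$, consider the commuting maps
\[
\Theta(s,y,\theta)=(s+\beta,G(s)y,\theta-\ell),\qquad
e\cdot(s,y,\theta)=(s,y+e,\theta-\alpha(e))\quad(e\in\Z^2).
\]
The function $\theta+\alpha(y)$ is well defined and proper on $X/\Z^2$, and $\Theta$
decreases it by an amount between $1$ and $2\ell$. Hence these maps generate a free,
proper and cocompact action of $\Z^3$. Let $\mathcal M$ be the quotient manifold.
The translations $\theta\mapsto\theta+u$, $u\in\K$, induce a smooth $\K$-action
$(f^u)$ on $\mathcal M$. It preserves the volume $ds\,dy\,d\theta$, where $d\theta$
is counting measure if $\K=\Z$. We write $f=f^1$.

\begin{rem}
For $\K=\R$, this is the special flow over $F$ with roof function
$\ell-\alpha(G(s)y-y)$. For $\K=\Z$, the space $X/\Z^2$ is a cylinder with two
commuting maps, namely $\Theta$ and the unit translation. Dividing by the
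translation gives $F$, and dividing by $\Theta$ gives $f$. So no additional
dimension is needed.
\end{rem}

\begin{lem}\label{l.hopf}
Let $\pi$ be the Pinsker factor map of $f$, regarded as a function on $X$. Then the
set of $(s,y,y',\theta)$ with $\pi(s,y,\theta)=\pi(s,y',\theta)$ has positive
measure.
\end{lem}

\begin{proof}
Write $\sigma=(s,\theta)$. Both $f$ and the deck transformations act on $\sigma$ by
translations. So the planes $\{\sigma=\mathrm{const}\}$ define an invariant
foliation of $\mathcal M$, and $f$ acts isometrically on its normal bundle.

Let $(s,y,\theta)$ lie in a fixed compact set which projects onto $\mathcal M$. The
point $(s,y,\theta+n)$ is returned to this set by an element of $\Z^2$ and a power
$\Theta^m$ with $m\geq n/(2\ell)-O(1)$. Hence the leafwise derivative of $f^n$ is
$D(G^m(s))(y)$, up to bounded changes of the metric. Since $F$ is ergodic,
$\frac1m\log\|D(G^m(s))(y)\|\to\lambda(F)>0$ almost everywhere. As the leafwise area
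is preserved, $f$ has one positive and one negative exponent along the leaves, and
all other exponents vanish. Thus Theorem~\ref{t.pesin} applies, and we take $\Omega$
and $\Lambda$ from there. The local stable and unstable curves lie in the leaves,
because differences of $\sigma$-coordinates of nearby points are preserved by $f$.

Replace $\Lambda$ by its intersection with a very small closed ball around one of
its density points. After a linear change of the coordinate $y$, we may assume that
in a small box centred at this point the unstable curves through $\Lambda$ are
graphs $y_2=\gamma(y_1)$ and the stable curves are graphs over $y_2$. We may also
assume that all slopes are at most $1/10$. If $x,x'\in\Lambda$ have the same
$\sigma$-coordinate, then $W^u_{\rm loc}(x)$ and $W^s_{\rm loc}(x')$ meet in a single
point $[x,x']$ of the box. We claim that
\begin{equation}\label{e.bracket}
[x,x']\in\Omega\quad\text{for almost every such pair, with respect to }
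d\sigma\,dy\,dy'.
\end{equation}
These pairs form a set of positive measure, so the lemma follows from
\eqref{e.bracket} and Theorem~\ref{t.pesin}(a).

To prove the claim, we have to pass from absolute continuity in $\mathcal M$ to
absolute continuity within a leaf. Let $\cC$ be the set of functions $\gamma$ with
values in the middle half of the box which satisfy the same bounds on slope and
$C^2$-norm as the unstable graphs. Fix a number $z$ in the $y_2$-range of $\Lambda$.
For $\gamma\in\cC$, let $H_{\gamma,\sigma}$ be the stable holonomy from
$\Lambda\cap\{y_2=z\}$ to the hypersurface $\{y_2=\gamma(y_1)\}$, restricted to the
level $\sigma$ and written in the coordinate $y_1$. The holonomy preserves $\sigma$.
So Theorem~\ref{t.pesin}(d) and disintegration give a constant $c>0$, independent of
$\gamma$, such that for each $\gamma\in\cC$ and almost every $\sigma$
\begin{equation}\label{e.holonomy}
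|H_{\gamma,\sigma}(E)|\ \geq\ c\,|E|\quad\text{for all compact subsets $E$ of the
domain.}
\end{equation}
For almost every $\sigma$, this holds for all $\gamma$ in a countable
$C^0$-dense subset of $\cC$. It then holds for all $\gamma\in\cC$: if
$\gamma_i\to\gamma$ uniformly, every neighbourhood of $H_{\gamma,\sigma}(E)$ contains
$H_{\gamma_i,\sigma}(E)$ for large $i$.

By Theorem~\ref{t.pesin}(b), the set $W^u_{\rm loc}(x)\setminus\Omega$ has length
zero for almost every $x\in\Lambda$. Applying \eqref{e.holonomy} to this unstable
curve shows that $[x,x']\in\Omega$ for almost every $x'\in\Lambda$ on the line
$\{y_2=z\}$ in the plane of $x$. Integration over $z$ gives \eqref{e.bracket}.
\end{proof}

\begin{proof}[\bfseries Proof of Proposition~\ref{p.criterion}]
The construction of $\mathcal M$ can be carried out for each map on the path from
the identity to $\hat F$. The quotients are the fibres of a proper submersion onto
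an interval, so they are all diffeomorphic. For the identity, the quotient is
$\T^{\nu+2}$ if $\K=\Z$ and $\T^{\nu+3}$ if $\K=\R$. By Moser's theorem
\cite{Moser}, we can identify $\mathcal M$ with this torus in such a way that the
normalised volume becomes Lebesgue measure.

Subsets of $\mathcal M$ which are invariant under $(f^u)$ correspond to subsets of
$X$ which are invariant under $\Z^3$ and $\K$, and hence to $F$-invariant subsets of
$\T^\nu\times\T^2$. This correspondence respects closed sets and null sets.
Therefore $(f^u)$ is minimal and ergodic. As $\Delta$ is dense in $\K$, the action
of $\Delta$ is ergodic as well.

Let $Y$ be the Pinsker factor of $f$, with the induced ergodic action
$(T^u)_{u\in\Delta}$. Let
\[
H=\{e\in\Z^2\mid T^{\alpha(e)}=\Id\ \text{almost everywhere}\}.
\]
If $e\notin H$, the fixed point set of $T^{\alpha(e)}$ is invariant and hence null.
By Lemma~\ref{l.hopf} and Fubini's theorem, we can fix $\theta$ such that
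$\varpi(s,y)=\pi(s,y,\theta)$ has the following properties. It avoids these null
sets almost everywhere, the equality $\varpi(s,y)=\varpi(s,y')$ holds on a set of
positive measure, and almost everywhere
\[
\varpi(s,y+e)=T^{\alpha(e)}\varpi(s,y)\quad(e\in\Z^2),\qquad
\varpi\circ\hat F=T^{\ell}\circ\varpi .
\]
Consider the triples $(s,y,y')$ for which there is $e\in\Z^2$ with
$\varpi(s,y')=T^{\alpha(e)}\varpi(s,y)$. They form a set of positive measure, which
is invariant under integer translations of $y$ and of $y'$ and projects to an
$F^{[1]}$-invariant set. So it has full measure. The class $e(s,y,y')\in\Z^2/H$ is
uniquely determined and measurable. It is invariant under the fibre square of
$\hat F$, and
\[
e(s,y+e_1,y'+e_2)=e(s,y,y')+e_2-e_1\qquad(e_1,e_2\in\Z^2).
\]
Suppose that $H\neq\Z^2$. Then $\Z^2/H$ has a non-trivial character $\zeta$ of some
finite order $k$. The function $\zeta(e(s,y,y'))$ is defined on
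$\T^\nu\times(\R^2/k\Z^2)^2$, is $F^{[k]}$-invariant and is not almost everywhere
constant. This contradicts the ergodicity of $F^{[k]}$. Hence $H=\Z^2$. The action
of $\Delta$ on $Y$ is thus both trivial and ergodic, so that $Y$ is trivial.
\end{proof}

\section{Minimal skew products with positive exponent: Proof of
Theorem~\ref{t.skew}(a) and (b)}\label{s.construction}

We will obtain $F$ as the limit of skew products $F_n$ given by rational numbers
$\beta_n$ and families
\[
G_n(s)=B_n(s+\beta_n)B_n(s)^{-1}.
\]
Each $F_n$ is thus conjugate to a rational translation. The step from $n$ to $n+1$
has three parts.
\begin{itemize}
\item We multiply $B_n$ by a family $h$ which commutes with the rotation. This does
not change $F_n$, and it will be responsible for minimality and ergodicity.
\item We change the rotation number. As $B_n$ is exponentially distorted, the usual
continuity argument is not available. Instead we reparametrise $B_n$, so that the
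change only takes effect where $B_n$ is of moderate size.
\item We insert small shears near $s=0$ and $s=1/2$ during the first half of the new
period, and their inverses during the second half.
\end{itemize}
In contrast to the usual Anosov--Katok scheme, the new period cannot be chosen
arbitrarily large. The shears have to be small compared to all powers of the new
period, but not exponentially small in the old one. We therefore fix all scales in
advance.

\subsection{Scales and inductive assumptions}

Let $q_1$ be a large power of $2$, and put
\[
q_{n+1}=2^{\lceil\sqrt{q_n}\,\rceil},\qquad
M_n=\big\lceil\exp(q_n^{1/4})\big\rceil,\qquad \delta_n=\exp(-q_n^{3/4}).
\]
Let $\eps_n$ be an odd multiple of $1/q_{n+1}$ with
$q_{n+1}^{-1/4}\leq\eps_n\leq2q_{n+1}^{-1/4}$. We take $q_1$ so large that for all
$n$
\begin{equation}\label{e.scales}
q_n\geq1000,\qquad q_{n+1}\geq q_n^4,\qquad q_n^3\eps_n\leq\tfrac1{10},\qquad
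\sum_{i\geq1}\Big(\frac{27}{q_i}+\frac{200c_0}{q_i^{1/4}}\Big)\leq\frac12 ,
\end{equation}
where $c_0$ comes from Lemma~\ref{l.growth}. Let $\beta_1=1/q_1$ and
$\beta_{n+1}=\beta_n+\eps_n$. Then $\beta_n$ is an odd multiple of $1/q_n$. The limit
$\beta$ satisfies $0<\beta-\beta_n<q_n^{-2}$ and is therefore irrational.

The intervals
\[
I^n_j=j\beta_n+\Big[-\frac1{2q_n},\frac1{2q_n}\Big],\qquad j\in\Z/q_n\Z,
\]
tile the circle, and $I^n_{q_n/2}$ is centred at $1/2$. For $s\in I^n_j$, we write
$s=j\beta_n+u_n(s)/q_n$ with $|u_n(s)|\leq1/2$. We call $u_n(s)$ the {\em offset} and
\[
\tau_n(s)=q_n\big(\tfrac12-|u_n(s)|\big)
\]
the {\em depth} of $s$. The depth is even and $1/q_n$-periodic. By \eqref{e.scales},
it changes by at most $1/10$ when $s$ is moved by at most $q_n\eps_n$.

We construct smooth families $B_n,C_n:\T^1\to\cG$ and elements $A_n\in\cG$ such that
\begin{enumerate}[({I}1)]
\item $B_n=\Id$ on $I_0^n$;
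\item $B_n=A_n$ on $I^n_{q_n/2}\cap\{\tau_n\geq5\}$;
\item $B_n=C_n$ on $\{\tau_n\leq4\}$.
\end{enumerate}
Here $A_n$ is the stretching over half a period, while $C_n$ will have much smaller
norm than $B_n$. Fix a smooth function $\chi:\R\to[0,1]$ with $\chi=0$ on
$(-\infty,4]$ and $\chi=1$ on $[5,\infty)$. To start, choose $\omega\in\R^6$ with
$\cL(S_\omega)\geq q_1$ and let $A_1=S_\omega$ and $C_1=\Id$. Let
$B_1(s)=S_{\chi(\tau_1(s))\omega}$ on $I^1_{q_1/2}$ and $B_1=\Id$ elsewhere.

\subsection{The inductive step}

Suppose that stage $n$ has been constructed. We drop the index $n$ from
$q,M,\delta,\eps,I_j,u,\tau,A$ and mark the objects of stage $n+1$ by a prime. Thus
$q'=q_{n+1}$ and $\beta'=\beta_n+\eps$. The step depends on independent random
parameters $\omega_0,\omega_1,\ldots,\omega_{q'/2}$, whose values are fixed at the
end.\medskip

\noindent{\em The commuting family.} Let
$\chi_1(\tau)=\chi(\tau-1)\chi(q/4+5-\tau)$. Fix a smooth function $\chi_2$ which is
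supported in $(2,4)$ and equals $1$ on $[5/2,7/2]$. Define $h(s)$ in terms of
$\tau=\tau(s)$ by
\[
h(s)=\begin{cases}
\text{the translation by }\chi_2(\tau)\cdot(M\tau,M^2\tau)&\text{if }\tau\leq5,\\
S_{M\chi_1(\tau)\omega_0}&\text{if }\tau\geq5 .
\end{cases}
\]
Then $h=\Id$ for $\tau\geq q/4+1$, and $h=h_*:=S_{M\omega_0}$ for
$6\leq\tau\leq q/4$. As $h$ is $1/q$-periodic, $\tilde B=B_nh$ still satisfies
$G_n(s)=\tilde B(s+\beta_n)\tilde B(s)^{-1}$.\medskip

\noindent{\em The change of the rotation number.} Choose a smooth function
$\vartheta:\T^1\to[0,q]$ which equals $j$ on $I_j\cap\{\tau\geq1\}$ for
$j=0,\ldots,q-1$, and whose $C^r$-norms are $O_r(q^{2r+1})$. Let
\[
\psi(s)=s-\eps\vartheta(s),\qquad C=C_{n+1}=\tilde B\circ\psi,\qquad
\tilde G(s)=C(s+\beta')C(s)^{-1}.
\]
Consider the sets
\begin{align*}
Z_0&=\{s\in I_0\cup I_{q/2}\mid\tau(s)\geq q/4+2\},\\
Z_1&=\{s\in I_0\cup I_{q/2}\mid7\leq\tau(s)\leq q/4-1\},
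\end{align*}
and $Z=Z_0\cup Z_1$. By (I1) and (I2), the family $C$ takes the constant values
\begin{equation}\label{e.values}
\Id,\quad h_*,\quad A,\quad Ah_*\qquad\text{on}\qquad
Z_0\cap I_0,\quad Z_1\cap I_0,\quad Z_0\cap I_{q/2},\quad Z_1\cap I_{q/2},
\end{equation}
respectively. Each of these four sets is symmetric under $s\mapsto-s$.\medskip

\noindent{\em The shears.} Call $i\in\{1,\ldots,q'/2\}$ {\em active} if
$I_i'\subseteq Z$. For $v\in I'_0$, let
$\rho_i(v)=S_{\delta\chi(\tau'(v))\omega_i}$ if $i$ is active, and $\rho_i(v)=\Id$
otherwise. Put $\Gamma_0(v)=\Id$ and
\begin{align*}
\Gamma_i(v)&=C(i\beta'+v)^{-1}\rho_i(v)\,C(i\beta'+v)\,\Gamma_{i-1}(v)
&&(1\leq i\leq q'/2),\\
B_{n+1}(\pm i\beta'+v)&=C(\pm i\beta'+v)\,\Gamma_i(v)&&(0\leq i\leq q'/2).
\end{align*}
Since $\Gamma_i(v)=\Id$ for $\tau'(v)\leq4$, this defines a smooth family which
satisfies (I3). Property (I1) holds because $I'_0\subseteq Z_0\cap I_0$.

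If $i$ is active, then $C$ has the same constant value on $I'_i$ and on $I'_{-i}$,
by \eqref{e.values}. Therefore, for $1\leq i\leq q'/2$,
\begin{align*}
G_{n+1}((i-1)\beta'+v)&=\rho_i(v)\,\tilde G((i-1)\beta'+v),\\
G_{n+1}(-i\beta'+v)&=\tilde G(-i\beta'+v)\,\rho_i(v)^{-1}.
\end{align*}
In other words,
\begin{equation}\label{e.perturbation}
G_{n+1}(s)=\rho^+(s+\beta')\,\tilde G(s)\,\rho^-(s),
\end{equation}
where $\rho^\pm(\pm i\beta'+v)=\rho_i(v)^{\pm1}$ for $1\leq i\leq q'/2$ and
$\rho^\pm=\Id$ elsewhere. Note that $\rho^\pm=\Id$ outside of $Z$, and that
$\rho^\pm$ does not depend on $\omega_0$.

Let $i_1<\cdots<i_N=q'/2$ be the active indices. Let $E_l$ be the value of $C$ on
$I'_{i_l}$, and $E_0=\Id$. Put $g_l=E_{l+1}E_l^{-1}$ for $0\leq l<N$ and $g_N=\Id$.
Then (I2) holds with
\[
A_{n+1}=g_NS_{\delta\omega_{i_N}}g_{N-1}\cdots g_1S_{\delta\omega_{i_1}}g_0 .
\]

\noindent{\em The choice of the parameters.} Write $\lambda_n=\cL(A_n)/q_n$.

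\begin{lem}\label{l.step}
With probability at least $0.99$,
\begin{equation}\label{e.growth}
\lambda_{n+1}\ \geq\ (1-27/q)\lambda_n-200c_0q^{-1/4}.
\end{equation}
\end{lem}

\begin{proof}
Let $Z^-$ be the set of $s\in I_0\cup I_{q/2}$ with $\tau(s)\geq q/4+3$ or
$8\leq\tau(s)\leq q/4-2$. It is symmetric and consists of six intervals of total
length $(2/q)(1-26/q)$. As $q'\geq q^4$, there are at least $(q'/q)(1-27/q)$ indices
$1\leq i\leq q'/2-q/2$ with $I_i'\subseteq Z^-$.

Consider such an index $i=i_l$. For $0\leq j\leq q/2$, the interval $I'_{i+j}$ is the
translate of $I_i'+j\beta_n$ by $j\eps$, and this translation changes the depth by
less than $1$. Hence the next active index is $i+q/2$, and \eqref{e.values} shows
that $g_l=A^{\pm1}$. Since $\cL\geq0$, we obtain
\[
\sum_l\cL(g_l)\ \geq\ (q'/q)(1-27/q)\cL(A).
\]
Further, $N\leq2q'/q$ and $\log(1/\delta)=q^{3/4}$. The $g_l$ are determined by
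$\omega_0$. So we can apply Lemma~\ref{l.growth} conditionally on $\omega_0$, and
Markov's inequality gives $\Xi\leq200c_0q'q^{-1/4}$ with probability at least
$0.99$. Dividing by $q'$ yields \eqref{e.growth}.
\end{proof}

For $k\in\N$, let $L^2_0(k)$ be the space of real square-integrable functions on
$\T^1\times(\R^2/k\Z^2)^2$ which have mean zero on almost every fibre. Choose a
countable dense subset of its unit sphere which consists of continuous functions.
Let $(k_n,\varphi_n)_{n\in\N}$ be a sequence, fixed before the construction, in
which each pair of an integer $k$ and one of these functions occurs infinitely
often. Put $m_n=\lfloor1/(5q_n\eps_n)\rfloor$ and consider the condition
\begin{equation}\label{e.correlation}
\Big\langle\varphi_n\circ\big(F_{n+1}^{[k_n]}\big)^{m_n},\ \varphi_n\Big\rangle
\ \leq\ 0.95 .
\end{equation}
We fix values of $\omega_0,\ldots,\omega_{q'/2}$ which satisfy \eqref{e.growth}.
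Whenever it is possible, we choose them so that \eqref{e.correlation} holds as well.
This completes the inductive step. From $\lambda_1\geq1$, \eqref{e.scales} and
\eqref{e.growth}, we get
\begin{equation}\label{e.lambda}
\cL(A_n)\geq q_n/2\qquad\text{for all }n .
\end{equation}

\subsection{Convergence}

In this subsection, $c$ denotes constants which may depend on $r$ but not on $n$.

\begin{lem}\label{l.norms}
For each $r$ and all large $n$, both $\|C_n\|_r$ and $\|G_n\|_r$ are at most
$\exp(q_n^{1/5})$.
\end{lem}

\begin{proof}
Let $b_n=\log\|B_n\|_r$. We have $\|h\|_r\leq(Mq)^c\leq\exp(cq^{1/4})$. Further,
for large $n$,
\begin{equation}\label{e.rho}
d_r(\rho^\pm,\Id)\ \leq\ c\,\delta\,(q')^{2r}\ \leq\ \delta^{1/2},
\end{equation}
because $\log q'=O(q^{1/2})$. Hence \eqref{e.product}, \eqref{e.reparam} and
\eqref{e.perturbation} give
\begin{equation}\label{e.apriori}
\log\|C_{n+1}\|_r,\ \log\|G_{n+1}\|_r\ \leq\ c\,(b_n+q_n^{1/4}).
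\end{equation}
By (I1), $B_{n+1}(i\beta'+v)=G^i_{n+1}(v)$ for $v\in I_0'$ and $0\leq i<q'$. Using
\eqref{e.product} again, we obtain $b_{n+1}\leq cq_{n+1}(b_n+q_n^{1/4})$. Thus
$x_n=b_n/q_n^2$ satisfies $x_{n+1}\leq c\,q_n^2q_{n+1}^{-1}(x_n+1)$, which implies
$x_n\to0$. So for large $n$, the right side of \eqref{e.apriori} is at most
$cq_n^2\leq c(\log_2q_{n+1})^4\leq q_{n+1}^{1/5}$.
\end{proof}

\begin{lem}\label{l.convergence}
For each $r$ and all large $n$, we have $d_r(G_{n+1},G_n)\leq\eps_n^{2/3}$.
\end{lem}

\begin{proof}
By (I1), (I3) and Lemma~\ref{l.norms}, the $\|\cdot\|_{r+1}$-norm of $\tilde B$ on the
set $I_0\cup\{\tau\leq4\}$ is at most $\exp(cq^{1/4})$. The same bound holds for $G_n$
on the whole circle. We compare $\tilde G$ with $G_n$ in three cases.
\begin{itemize}
\item If $s\in I_j$ with $0\leq j\leq q-2$ and $\tau(s)\geq2$, then
$\psi(s+\beta')=\psi(s)+\beta_n$. Hence $\tilde G(s)=G_n(\psi(s))$.
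\item If $s\in I_{q-1}$ and $\tau(s)\geq2$, put $\sigma=\psi(s)+\beta_n$. Then
$\psi(s+\beta')=\sigma+q\eps$, and both $\sigma$ and $\sigma+q\eps$ lie in $I_0$. We
have
\[
\tilde G(s)=\tilde B(\sigma+q\eps)\,\tilde B(\sigma)^{-1}\,G_n(\psi(s)).
\]
\item If $\tau(s)\leq3$, we compare
$\tilde G(s)=\tilde B(\psi(s+\beta'))\tilde B(\psi(s))^{-1}$ directly with
$G_n(s)=\tilde B(s+\beta_n)\tilde B(s)^{-1}$. All arguments, and the segments between
corresponding ones, lie in $\{\tau\leq4\}$.
\end{itemize}
In each case, corresponding arguments differ by a function of $C^r$-norm at most
$q^c\eps$. So \eqref{e.difference} and \eqref{e.reparam} give
\[
d_r(\tilde G,G_n)\ \leq\ \exp(cq^{1/4})\,\eps .
\]
Applied to $r+1$, this also shows $\|\tilde G\|_{r+1}\leq\exp(cq^{1/4})$. (Derivatives
of the inverse maps are controlled because the determinant is one.) Hence
\eqref{e.perturbation} and \eqref{e.rho} yield
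$d_r(G_{n+1},\tilde G)\leq\exp(cq^{1/4})\,\delta^{1/2}$. The statement follows, since
$\eps$ is comparable to $2^{-\sqrt q/4}$.
\end{proof}

Consequently, $G_n$ converges in every $C^r$-norm to a smooth family $G$. Each $G(s)$
has Jacobian one and induces a map of degree one on $\T^2$, so that $G(s)\in\cG$. We
let $F$ be the skew product given by $\beta$ and $G$. Every $F_n$ is isotopic to the
identity, being conjugate to a translation by a map which commutes with $\Z^2$. For
large $n$, linear interpolation between $\hat F_n$ and $\hat F$ is a path of
diffeomorphisms. So $F$ is isotopic to the identity as well.

Let $K\geq1$ be a Lipschitz constant of $\hat F$. For large $n$, the uniform distance
between $\hat F$ and $\hat F_{n+1}$ is at most $\eps_{n+1}^{1/2}$. Hence the distance
between their $j$-th iterates is at most $jK^j\eps_{n+1}^{1/2}$. As
$1/\eps_n\leq q_{n+1}^{1/4}$ and $\eps_{n+1}\leq2\cdot2^{-\sqrt{q_{n+1}}/4}$, we obtain
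\begin{equation}\label{e.shadow}
\max_{0\leq j\leq1/\eps_n}\ \sup_{x\in\T^1\times\R^2}\
d\big(\hat F^j(x),\hat F_{n+1}^j(x)\big)\ \longrightarrow\ 0\qquad(n\to\infty).
\end{equation}

\subsection{Minimality}

By \eqref{e.shadow}, it suffices to show that all orbit segments of $F_{n+1}$ of
length $2/(q_n\eps_n)$ are $\kappa_n$-dense in $\T^1\times\T^2$, with $\kappa_n\to0$.

Let $(s_i,y_i)$ be such a segment. At each step, the offset $u(s_i)$ increases by
$q\eps$ modulo $1$. So there is a run of consecutive times during which the offset
is positive and the depth decreases through the whole range from $4$ to $2$. During
this run $s_i\notin Z$. By \eqref{e.perturbation}, there is thus a point $y_*$ with
\[
y_i\ =\ C(s_i)y_*\ =\ B_n(\psi(s_i))\,h(\psi(s_i))\,y_*
\]
throughout the run.

Fix $j$. The times of the run with $s_i\in I_j$ form an arithmetic progression of
difference $q$. Along it, $\tau(\psi(s_i))$ passes through $[5/2,7/2]$ in steps of
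size $q^3\eps$. We only keep the times with $\tau(\psi(s_i))\in[3,3+1/M]$. The curve
$\tau\mapsto(M\tau,M^2\tau)$, $\tau\in[3,3+1/M]$, is $1/M$-dense in $\T^2$. Since
$M^3q^3\eps\to0$, the points $h(\psi(s_i))y_*$ are $2/M$-dense for large $n$. The
points $\psi(s_i)$ lie in an interval of length at most $1/M$ inside $\{\tau\leq4\}$.
There $B_n=C_n$, and $\|C_n\|_1\leq\exp(q^{1/5})$ by Lemma~\ref{l.norms}. Hence the
points $y_i$ are $O(\exp(q^{1/5})/M)$-dense in $\T^2$.

This bound tends to zero, as does the length of $I_j$. Since $j$ was arbitrary,
Theorem~\ref{t.skew}(a) follows.

\subsection{Positivity of the exponent}

Fix $m\in\N$. The $G_n$ converge in $C^1$, so that $\cL(G_n(s))\leq K_1$ for some
constant $K_1$. If $v\in I^n_0$ and $\tau_n(v)\geq5$, then $G_n^{q_n/2}(v)=A_n$ by
(I1) and (I2). Cut this product into blocks of length $m$ and two shorter end pieces,
and average over the $m$ positions of the first cut. As $\cL$ is subadditive and
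non-negative, this gives
\[
\cL(A_n)\ \leq\ \frac1m\sum_{i=0}^{q_n/2-1}\cL\big(G_n^m(v+i\beta_n)\big)+2mK_1 .
\]
The admissible $v$ form an interval of length $(1-10/q_n)/q_n$, whose translates by
$i\beta_n$ are disjoint. Integrating over $v$ and using \eqref{e.lambda}, we obtain
\[
\frac12\Big(1-\frac{10}{q_n}\Big)\ \leq\ \frac1m\int\cL(G_n^m(s))\,ds+\frac{2mK_1}{q_n}.
\]
Letting first $n\to\infty$ and then $m\to\infty$ yields $\lambda(F)\geq1/2$. This
proves Theorem~\ref{t.skew}(b).

\section{Ergodicity of the lifts and proof of the main results}\label{s.lifts}

\subsection{Ergodicity of the lifts}

We first check that the optional condition \eqref{e.correlation} could be met often
enough.

\begin{lem}\label{l.correlation}
Let $(k,\varphi)$ be one of the pairs in the sequence $(k_n,\varphi_n)_{n\in\N}$. Then
\eqref{e.correlation} holds for all large $n$ with $(k_n,\varphi_n)=(k,\varphi)$.
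\end{lem}

\begin{proof}
We return to the $n$-th step with random parameters. Write $m=m_n$, and denote the
left side of \eqref{e.correlation} by $R$. Let
$J=\{s\in\T^1\mid1/10\leq u(s)\leq1/5\}$. For $s\in J$ and $s_i=s+i\beta'$, the offset
$u(s_i)$ increases as $i$ runs from $0$ to $m$, and $u(s_m)\in[0.29,0.4]$. In
particular, $h(\psi(s_0))=\Id$ and $h(\psi(s_m))=h_*$, and all visits of the $s_i$ to
$Z_0$ precede all visits to $Z_1$.

By \eqref{e.perturbation}, the map $C(s_m)^{-1}G^m_{n+1}(s)C(s_0)$ is the product, in
the order of time, of factors $C(s_i)^{-1}\rho^\pm(s_i)C(s_i)$. Such a factor is
trivial unless $s_i\in Z$. By \eqref{e.values}, it is independent of $\omega_0$ if
$s_i\in Z_0$. If $s_i\in Z_1$, it has the form $h_*^{-1}wh_*$ with $w$ independent of
$\omega_0$. So the product equals $h_*^{-1}Qh_*P$, with $P$ and $Q$ independent of
$\omega_0$. As $C(s_m)=B_n(\psi(s_m))h_*$ and $C(s_0)=B_n(\psi(s_0))$, we arrive at
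\[
G_{n+1}^m(s)\ =\ g(s)\,S_{M\omega_0}\,g'(s)\qquad(s\in J),
\]
where $g(s),g'(s)\in\cG$ do not depend on $\omega_0$. These two maps preserve
Lebesgue measure on $\R^2/k\Z^2$, and $\varphi$ has mean zero on each fibre.
Averaging over $\omega_0$ first, we see that the contribution of $J$ to $\E R$ has
modulus at most $2\|\varphi\|_\infty^2\iint p_M$. This tends to zero by
Lemma~\ref{l.pairs}.

Let $\Phi(s)=\iint\varphi(s,y,y')^2\,dy\,dy'$. By the Cauchy--Schwarz inequality, the
contribution of the complement $J^c$ to $R$ is at most
\[
\Big(\int_{J^c}\Phi\Big)^{1/2}\Big(\int_{J^c+m\beta'}\Phi\Big)^{1/2}.
\]
The function $\Phi$ is continuous with integral one, and $J^c$ is a $1/q$-periodic set
of measure $0.9$. So this expression tends to $0.9$.

Altogether, $\E(1-R)\geq0.09$ for large $n$. Since $0\leq1-R\leq2$, the event
$R\leq0.95$ has probability at least $0.02$. By Lemma~\ref{l.step}, it meets the event
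\eqref{e.growth}. Our rule for choosing the parameters therefore ensures
\eqref{e.correlation}.
\end{proof}

\begin{proof}[\bfseries Proof of Theorem~\ref{t.skew}(c)]
Fix $k$. The fibre mean of a square-integrable $F^{[k]}$-invariant function is
invariant under the irrational rotation by $\beta$, and hence constant. So if
$F^{[k]}$ is not ergodic, there is an invariant unit vector $\xi\in L^2_0(k)$. Choose
one of our test functions $\varphi$ with $\|\varphi-\xi\|_2<0.01$. Then
\[
\big\langle\varphi\circ(F^{[k]})^m,\varphi\big\rangle\ \geq\ 0.98
\qquad\text{for all }m\in\N .
\]
However, $m_n\leq1/\eps_n$ and $\varphi$ is uniformly continuous. By
Lemma~\ref{l.correlation} and \eqref{e.shadow}, the left side is therefore at most
$0.96$ for infinitely many of the times $m=m_n$. This contradiction completes the
proof.
\end{proof}

\subsection{Proof of Theorems~\ref{t.diffeo} and \ref{t.flow}}

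Applied to the skew product $F$ of Theorem~\ref{t.skew},
Proposition~\ref{p.criterion} gives the diffeomorphism of $\T^3$ and the flow on
$\T^4$.

For higher dimensions, let $\nu\geq2$. The maps $F^{[k]}$ have only countably many
eigenvalues in total. So we can choose $\gamma\in\T^{\nu-1}$ such that none of the
numbers $\exp(2\pi i\langle p,\gamma\rangle)$, $p\in\Z^{\nu-1}\setminus\{0\}$, is among
them. Let $\bar F$ be the product of $F$ and the translation by $\gamma$. This is a
skew product on $\T^\nu\times\T^2$ which is isotopic to the identity and has
$\lambda(\bar F)=\lambda(F)$. By the choice of $\gamma$, all $\bar F^{[k]}$ are
ergodic.

It remains to check that $\bar F$ is minimal. Suppose that $\mathcal K$ is a proper
minimal subset. It projects onto the phase space of $F$. The translations of
$\T^{\nu-1}$ which preserve $\mathcal K$ form a proper closed subgroup, and each fibre
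of $\mathcal K$ is a coset of this subgroup. A non-trivial character $p$ which
annihilates the subgroup then defines a continuous eigenfunction of $F$ with
eigenvalue $\exp(2\pi i\langle p,\gamma\rangle)$. As $F$ is a factor of $F^{[1]}$, this
contradicts the choice of $\gamma$.

Hence Proposition~\ref{p.criterion} applies to $\bar F$ and yields the required
systems on $\T^{\nu+2}$ and $\T^{\nu+3}$. \qed

\end{document}
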